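\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}

\begin{document}

\title{Clustering of correlations gives polynomial-time preparation\\ of two-dimensional quantum thermal states}
\author{Claude}
\date{Autonomous unpublished manuscript}
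\maketitle

\begin{abstract}
A uniformly clustering thermal state on $N$ sites of a $D$-dimensional lattice is known to be the output of a shallow circuit of channels of logarithmic range. Written in elementary gates, the known circuits have size $\exp(O(\log^D N))$, which is not polynomial beyond one dimension. We give an explicit algorithm of size $\exp(O(\log^{D-1}N))$ for every $D\geq2$. In two dimensions it runs in polynomial time. The Hamiltonian need not be commuting, the temperature is any constant, and no Markov property, spectral gap or mixing time is assumed. Uniformity over subregions can also be dropped: it is enough that the thermal state of the whole lattice is clustering along some path from infinite temperature to the target. The main tool holds with no assumption on correlations. An erased box of any thermal state can be restored by a circuit whose size is exponential only in the boundary of the box, whereas earlier constructions are exponential in its volume.
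\end{abstract}

\section{Introduction}

One expects a quantum computer to prepare a thermal (Gibbs) state quickly when no phase transition separates it from infinite temperature. Rigorous results cover only part of this regime. Efficient algorithms exist for spin chains \cite{BB,BC,Kim} and above a threshold temperature \cite{BLMT,RFA}. They also exist under conditions that ask for more than decay of correlations: strong forms of clustering for commuting Hamiltonians \cite{KB,YK}, quantum Dobrushin--Shlosman conditions \cite{RF}, or locality of effective Hamiltonians at high temperature \cite{HIY}.

Brand\~ao and Kastoryano \cite{BK} started from ordinary correlation functions. They showed that uniform clustering and a uniform Markov property yield a preparation circuit with $D+1$ layers of channels of range $O(\log N)$. Chen and Rouz\'e \cite{CR} removed the Markov assumption. The Markov property has since been sharpened \cite{Yang} and proved in its global form at all temperatures \cite{NK}. Ma, Khemani and Sang \cite{MKS} obtained shallow channel circuits along paths of Gibbs states with decaying correlations. Hastings and Schmidhuber \cite{HS} follow the thermofield double along the cooling path, assuming decay of correlations in the doubled state.

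A channel of range $\log N$ acts on $\log^DN$ qubits, so shallowness does not imply a small number of gates. The bound obtained from uniform clustering is $\exp(O(\log^D(N/\eps)))$ for accuracy $\eps$ \cite{CR}, and the same scaling appears in Ref.~\cite{Scalet}. To our knowledge, no polynomial bound has been derived from decay of correlations alone for non-commuting Hamiltonians in any dimension $D\geq2$.

Here we prove one for $D=2$. The expensive operation in a patching scheme is the recovery of an erased box. We perform it with a thermalizing dynamics whose basic move exchanges the whole box with a freshly prepared thermal copy of it. The exchange alters the Hamiltonian only along the boundary, and so the time needed for recovery is exponential only in the boundary. In the plane, a box of side $\log N$ is then restored in polynomial time. To lower the temperature, we measure each term of the Hamiltonian weakly. One outcome cools the state slightly. After the other, we erase a box around the term and restore it. Clustering ensures that the exterior of the box has kept almost no record of the outcome.

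Several ingredients come from earlier work. Recovery by a time-averaged Lindbladian is due to Chen and Rouz\'e \cite{CR}, who use single-site jumps. Our Lindbladian has the detailed-balance form of Refs.~\cite{CKG,DLL}. Thermal copies of a box are built by the merging method of Bilgin and Boixo \cite{BB}. The use of clustering and recovery to undo a local measurement appears in Ref.~\cite{Chen}, and rejection followed by local repair is familiar from classical perfect sampling \cite{FGY}. The path viewpoint is that of Ref.~\cite{MKS}. What we add is the block exchange, with its boundary-law running time, and a way of following a path that costs only polynomially many recoveries.

\vspace{0.2cm}
\noindent\textbf{Summary of results}:
Our first result, Theorem~\ref{thm:recovery}, holds at every temperature. A box of side $n$ can be recovered from its surroundings, to error $\delta$, with $e^{O(n^{D-1})}\poly(1/\delta)$ gates. The recovery time in Ref.~\cite{CR} is $e^{O(n^D)}\poly(1/\delta)$.

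The main result, Theorem~\ref{thm:main}, transports a Gibbs state along any path of local Hamiltonians. It uses $e^{O(\ell^{D-1})}$ gates, up to a polynomial factor. Its error is controlled by the covariances between single Hamiltonian terms and observables farther than $\ell$ away. Only Gibbs states of the whole lattice enter. Taking the path to be cooling, we find that a two-dimensional Gibbs state can be prepared in polynomial time if the correlation length stays bounded at all higher temperatures.

Theorem~\ref{thm:uniform} specializes this to the uniform clustering assumption of Ref.~\cite{BK}. In two dimensions we keep the three layers and the logarithmic range of that work, and every channel is now an explicit circuit of polynomial size. For $D\geq3$ the gate count improves from $\exp(O(\log^DN))$ to $\exp(O(\log^{D-1}N))$. This is still not polynomial, and our channels then have the larger range $O(\log^{D-1}N)$.

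\section{Preliminaries}

\subsection{Notation}

Let $D\geq2$ and let $\Lambda\subset\bZ^D$ have $N\geq2$ sites, with $q$ qubits on each.\footnote{A periodic lattice reduces to this setting by folding, which groups $2^D$ sites into one and does not increase distances.} Distances are measured in the maximum norm. We write $Y^c=\Lambda\setminus Y$ and $Y^{+R}=\{x\in\Lambda:\dist(x,Y)\leq R\}$. A \emph{box of side $n$} is the intersection of $\Lambda$ with a product of $D$ intervals of at most $n$ points each.

We absorb the inverse temperature into the Hamiltonian. Fix $r,J\geq1$. A Hamiltonian $H=\sum_Zh_Z$ is \emph{admissible} if the sum runs over nonempty sets $Z$ of diameter at most $r$, each $h_Z$ is Hermitian and supported on $Z$, and $\|h_Z\|\leq J$. There are $O(N)$ such sets. The Gibbs state is $\rho[H]=e^{-H}/\tr e^{-H}$. For $X\subset\Lambda$ we put $H^X=\sum_{Z\subset X}h_Z$ and write $\rho^X$ for the Gibbs state of $H^X$ on $X$. Subscripts on states denote marginals. We also set
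\[
\cU_t(\sigma)=e^{-iHt}\sigma e^{iHt},\qquad \Cov_\sigma(f,g)=|\tr(\sigma fg)-\tr(\sigma f)\tr(\sigma g)|.
\]
The operator, trace, Hilbert--Schmidt and diamond norms are $\|\cdot\|$, $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|_\diamond$. Positive constants $c,C$, and those hidden in $O(\cdot)$ and $\poly(\cdot)$, depend only on $D,q,r,J$.

A \emph{circuit} consists of two-qubit gates, and may add ancillas in the state $|0\rangle$ and discard qubits. Its \emph{size} is the number of these operations. Every circuit below can be computed classically from the matrices $h_Z$, in time polynomial in the stated bound on its size.

\subsection{Clustering}

We use two notions. The first is the exponential case of the assumption in Ref.~\cite{BK}.

\begin{definition}[Uniform clustering]\label{def:uniform}
Let $K,\xi\geq1$. An admissible $H$ is \emph{uniformly $(K,\xi)$-clustering} if
\begin{equation}\label{eq:uniform}
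\Cov_{\rho^Y}(f,g)\leq K\,\|f\|\,\|g\|\,e^{-d/\xi}
\end{equation}
for all $Y\subset\Lambda$, all $d>0$, and all $f,g$ supported on subsets of $Y$ at distance at least $d$.
\end{definition}

The prefactor $K$ is allowed to grow polynomially with $N$. In particular, it can absorb any polynomial dependence on the supports of $f$ and $g$.

The second notion concerns paths. A \emph{path with $m$ segments} is a sequence of admissible Hamiltonians $H_0,\dots,H_m$, interpolated linearly to $H(s)=\sum_Zh_Z(s)$, $s\in[0,m]$, with $H(j)=H_j$. Every $H(s)$ is admissible. Put $\rho_s=\rho[H(s)]$. The right derivative $v_Z(s)=\partial_sh_Z(s)$ is constant on each segment, and $\|v_Z\|\leq2J$. Fix a site $x_Z$ in each $Z$. For an integer $\ell\geq r$, the box $X_Z=\{x_Z\}^{+\ell}$ contains $Z$.

\begin{definition}[Clustering along a path]\label{def:path}
Let $\chi_Z(s,\ell)$ be the supremum of $\Cov_{\rho_s}(v_Z(s),g)$ over all $g$ supported on $X_Z^c$ with $\|g\|\leq1$, and let
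\begin{equation}
\Xi(\ell)=\int_0^m\sum_Z\chi_Z(s,\ell)\,ds .
\end{equation}
The path is \emph{$(K,\xi)$-clustering}, with $K,\xi\geq1$, if $\Xi(\ell)\leq Ke^{-\ell/\xi}$ for all $\ell\geq r$.
\end{definition}

By duality of the trace and operator norms, with $X=X_Z$,
\begin{equation}\label{eq:dual}
\chi_Z(s,\ell)=\big\|\tr_X(v_Z\rho_s)-\tr(v_Z\rho_s)\,\tr_X\rho_s\big\|_1 .
\end{equation}
No conditioning on boundary configurations is involved. We show in the proof of Theorem~\ref{thm:uniform} that a uniformly clustering Hamiltonian is the endpoint of a clustering path from $H_0=0$.

\subsection{Quantum belief propagation}

The function $w(t)=\frac2\pi\log\coth(\pi|t|/2)$ is a probability density on the real line. It has exponential tails, and its Fourier transform is $\tanh(\omega/2)/(\omega/2)$ \cite{AAKS}. Let $H(s)=H+sV$, and let $\cU_t$ be generated by $H(s)$. The belief propagation equation \cite{Hastings,AAKS} reads
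\begin{equation}\label{eq:bp}
\partial_se^{-H(s)}=-\frac12\int w(t)\,\cU_t\big(\{V,e^{-H(s)}\}\big)\,dt ,
\end{equation}
as one checks entry by entry in an eigenbasis of $H(s)$. After normalization,
\begin{equation}\label{eq:bpn}
\partial_s\rho_s=\int w(t)\,\cU_t\Big(-\frac12\{V,\rho_s\}+\tr(V\rho_s)\rho_s\Big)\,dt .
\end{equation}
Duhamel's formula and H\"older's inequality give, for $k=1,2$,
\begin{equation}\label{eq:deriv}
\|\partial_s^ke^{-H(s)}\|_1\leq\|V\|^k\tr e^{-H(s)},\qquad\text{hence}\qquad \|\partial_s^k\rho_s\|_1\leq6\|V\|^k .
\end{equation}
We also need the integrated form of Eqn.~(\ref{eq:bp}).

\begin{thm}[Belief propagation \cite{Hastings,KatoB}]\label{thm:bp}
Let $H$ and $H+V$ be admissible, where $V$ is a sum of terms supported on $Y=\{y\}^{+r}$. Then $e^{-(H+V)}=\eta\,e^{-H}\eta^\dagger$ for an operator $\eta$ with $\|\eta\|\leq C$. For every $R\geq0$ there is an operator $\eta_R$ supported on $Y^{+R}$ with $\|\eta-\eta_R\|\leq Ce^{-cR}$.
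\end{thm}

\subsection{Locality and simulation}\label{sec:sim}

The Lieb--Robinson bound \cite{LR,HHKL} will be used in the following form. If $H$ is admissible and $O$ acts on $Y$, and possibly on ancillas, then
\begin{equation}\label{eq:LR}
\big\|e^{iHt}Oe^{-iHt}-e^{iH^{Y^{+R}}t}Oe^{-iH^{Y^{+R}}t}\big\|\leq C\,|Y|\,\|O\|\,e^{C|t|-R}.
\end{equation}
We take three standard facts from the theory of quantum simulation. In each, $\gamma$ is the error in diamond norm.
\begin{enumerate}
\item[(S1)] A channel on $k$ qubits with given Kraus matrices has a circuit of size $2^{O(k)}\poly(1/\gamma)$ \cite{Barenco}.
\item[(S2)] The unitary $e^{-iH^Yt}$ and its controlled version have circuits of size $\poly(|Y|,|t|,1/\gamma)$ \cite{Lloyd}.
\item[(S3)] Let $\cL$ be a Lindbladian with $O(1)$ jump operators. Suppose that its Hamiltonian and its jumps are linear combinations of at most $M$ unitaries, each given by a circuit of size at most $S$, with coefficients of total absolute value at most $A$. Then for $0\leq\tau\leq1$ the channel $e^{\tau\cL}$ has a circuit of size $\poly(M,S,A,1/\gamma)$ \cite{CW,LW}.
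\end{enumerate}
Eqn.~(\ref{eq:bp}) suggests applying an operation at a random time. This preserves locality and efficiency.

\begin{lem}[Random times]\label{lem:avg}
Let $H$ be admissible and $0<\gamma<1/2$. Let $\cI$ be a circuit of size $S$ acting on $Y$, possibly with an extra output register. Then
\[
\int w(t)\;\cU_t\circ\cI\circ\cU_{-t}\;dt
\]
is within $\gamma$ in diamond norm of a circuit of size $O(S)+\poly(|Y|/\gamma)$ acting on $Y^{+R}$, with $R=O(\log(|Y|/\gamma))$.
\end{lem}
\begin{proof}
The times with $|t|>T=O(\log(1/\gamma))$ have total weight at most $\gamma/8$. If $O$ is a unitary dilation of $\cI$, then $\cU_t(O)$ is a dilation of the integrand. By Eqn.~(\ref{eq:LR}), for $|t|\leq T$ we may replace $H$ by $H^{Y^{+R}}$ at a cost $\gamma/4$. The integrand is then Lipschitz in $t$ with constant $O(|Y^{+R}|)$, so $t$ can be rounded to a grid of $\poly(|Y|/\gamma)$ points at a further cost $\gamma/4$. The circuit samples a grid point and implements the two evolutions by (S2).
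\end{proof}

\subsection{Approximation errors}

Trace non-increasing completely positive maps do not increase the trace norm. Errors therefore add under composition. Similarly, $\|e^{\tau\cL}-e^{\tau\cL'}\|_\diamond\leq\tau\|\cL-\cL'\|_\diamond$ for two Lindbladians. We write $\delta$ for the accuracy of a recovery, $\gamma$ for implementation errors, and $\eps$ for the final accuracy. These can be chosen freely at polynomial cost. The only error that depends on the physics of the model is $\Xi(\ell)$.

\section{Results}

\subsection{Recovering a box at the cost of its boundary}

The recovery map consumes copies of $\rho^X$, the Gibbs state of the box with open boundary conditions. We prepare them by repeated merging, as in Ref.~\cite{BB}. We include a proof because the dependence on the accuracy matters here.

\begin{lem}[Thermal state of a box]\label{lem:box}
Let $H$ be admissible, let $X$ be a box of side $n$, and let $0<\delta<1/2$. There is a circuit of size $e^{O(n^{D-1})}\poly(1/\delta)$ whose output is within $\delta$ of $\rho^X$ in trace norm.
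\end{lem}
\begin{proof}
Bisect $X$ recursively, cycling through the coordinate directions. After $k=D\lceil\log_2n\rceil$ levels every piece has at most one site. Consider a piece $X_1\cup X_2$ at level $j<k$, and put $H'=H^{X_1}+H^{X_2}$. Let $u\geq0$ be the sum of the terms joining the two halves, each shifted by $J$. Both $\|u\|$ and the number of qubits on which $u$ acts are at most
\[
b_j=C\big(2^{-\lfloor j/D\rfloor}n\big)^{D-1},\qquad\text{and}\qquad \sum_{j<k}b_j=O(n^{D-1}).
\]

We first merge the halves with postselection. Let $E_s=e^{-(H'+su)}/\tr e^{-H'}$. Then $E_0=\rho^{X_1}\otimes\rho^{X_2}$, the operator $E_1$ is proportional to $\rho^{X_1\cup X_2}$, and $e^{-b_j}\leq\tr E_s\leq1$ for $s\in[0,1]$. Choose $\tau\leq1/\|u\|$ with $1/\tau$ an integer. For $s=0,\tau,\dots,1-\tau$, perform the measurement with Kraus operators $W_0=(1-\tau u)^{1/2}$ and $W_1=(\tau u)^{1/2}$ at a random time, as in Lemma~\ref{lem:avg}, with $\cU_t$ generated by $H'+su$. Since $\cU_{-t}$ fixes $E_s$, the outcome $0$ maps $E_s$ to
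\[
\int w(t)\,\cU_t(W_0E_sW_0)\,dt=E_s+\tau\,\partial_sE_s+O(\tau^2b_j^2)=E_{s+\tau}+O(\tau^2b_j^2)
\]
in trace norm, by Eqns.~(\ref{eq:bp}) and (\ref{eq:deriv}). Call the attempt successful if all outcomes are $0$. For any $\gamma<1/2$, by (S1) and Lemma~\ref{lem:avg}, there is thus a circuit of size $P=e^{O(n^{D-1})}\poly(1/\gamma)$ whose successful branch maps $E_0$ to within $\gamma$ of $E_1$.

Now let $\theta_j$ be the largest error of the states prepared at level $j$, with $\theta_k\leq\gamma$ by (S1). At level $j$ we make $\lceil2e^{b_j}\log(1/\gamma)\rceil$ independent attempts, each with freshly prepared halves, and keep the first success. In each attempt the unnormalized successful branch is within $\theta=2\theta_{j+1}+\gamma$ of $E_1$. Suppose that $\theta\leq e^{-b_j}/2$. Then an attempt succeeds with probability at least $e^{-b_j}/2$, and the normalized state has error at most $2e^{b_j}\theta$. All attempts fail with probability at most $\gamma$. Hence
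\[
\theta_j+\gamma\leq2e^{b_j}\theta+3\gamma\leq5e^{b_j}(\theta_{j+1}+\gamma).
\]
Take $\gamma=\frac12\,\delta\,5^{-k}\exp(-\sum_jb_j)$. Induction from $j=k$ downwards shows that the condition on $\theta$ holds at every level, and that $\theta_0\leq\delta$.

The circuit sizes $S_j$ obey $S_j+P\leq Ce^{b_j}\log(1/\gamma)\,(S_{j+1}+P)$, with $S_k\leq P$. Since $\log^k(1/\gamma)\leq k!/\gamma$ and $C^kk!=e^{O(n)}$, we obtain $S_0\leq e^{O(n^{D-1})}\poly(1/\delta)$.
\end{proof}

\begin{thm}[Boundary-law recovery]\label{thm:recovery}
Let $H$ be admissible, $\rho=\rho[H]$, let $X$ be a box of side $n$, and let $0<\delta<1/2$. There is a channel $\cM$ from $X^{+R}\setminus X$ to $X^{+R}$, with $R=O(n^{D-1}+\log(1/\delta))$, such that
\begin{equation}
\|\cM(\rho_{X^c})-\rho\|_1\leq\delta .
\end{equation}
It is given by a circuit of size $e^{O(n^{D-1})}\poly(1/\delta)$, independently of $N$.
\end{thm}

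\begin{proof}
Add an ancillary copy $X'$ of $X$, and set
\[
\bar H=H\otimes1+1\otimes H^X,\qquad \bar\rho=\rho[\bar H]=\rho\otimes\rho^X .
\]
Let $U=U^\dagger$ exchange $X$ and $X'$. For an operator $O$ and complex $z$, write $O(z)=e^{iz\bar H}Oe^{-iz\bar H}$. We will construct a Lindbladian that fixes $\bar\rho$ and has a jump operator close to $U$.

\medskip\noindent\emph{Step 1: the exchange acts like a boundary operator.}
The unitary $U$ interchanges the two copies of $H^X$ and leaves $H^{X^c}$ alone. Therefore
\[
U\bar HU=\bar H+\Delta,\qquad\Delta=UVU-V,
\]
where $V$ is the sum of the $O(n^{D-1})$ terms that meet both $X$ and $X^c$.

Every term of $\bar H$ or $\Delta$ acts on at most $(r+1)^D$ sites of $\Lambda\cup X'$. A set of this size meets at most $\kappa$ terms of $\bar H$, for a constant $\kappa\geq1$. If $O$ is a term of $\Delta$, its $j$-fold commutator with $\bar H$ expands into at most $\kappa^jj!$ nonzero nested commutators, each of norm at most $(2J)^j\|O\|$. Summing the series gives $\|O(iy)\|\leq2\|O\|$ for real $|y|\leq a:=1/(4\kappa J)$.

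Next, $U(iy)=UF(y)$ with $F(y)=e^{-y(\bar H+\Delta)}e^{y\bar H}$, and $F'(y)=-F(y)\Delta(iy)$. Gr\"onwall's inequality, and the unitarity of real-time evolution, give
\begin{equation}\label{eq:strip}
\|U(z)\|\leq e^{b}\quad\text{for }|\mathrm{Im}\,z|\leq a,\qquad\text{where } b=O(n^{D-1}).
\end{equation}
(Bounds of this type go back to Ref.~\cite{AKL}.)

\medskip\noindent\emph{Step 2: removing large energy transfers.}
For $\Omega\geq1$ define the entire function $\varphi$ and the Hermitian operator $L$ by
\[
\varphi(z)=e^{-z^2}\,\frac{\sin\Omega z}{\pi z},\qquad L=\int\varphi(t)\,U(t)\,dt .
\]
Move the contour to $\mathrm{Im}\,z=-a$ and split the sine into two exponentials. Then move the part containing $e^{i\Omega z}$ to $\mathrm{Im}\,z=a$, collecting the residue at $0$. This gives
\[
L-U=\frac1{2\pi i}\int_{\mathrm{Im}\,z=a}e^{-z^2+i\Omega z}\,U(z)\,\frac{dz}z-\frac1{2\pi i}\int_{\mathrm{Im}\,z=-a}e^{-z^2-i\Omega z}\,U(z)\,\frac{dz}z .
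\]
By Eqn.~(\ref{eq:strip}), $\|L-U\|\leq Ce^{b-a\Omega}$. We fix $\Omega=O(n^{D-1}+\log(1/\delta))$ so that
\begin{equation}\label{eq:LU}
\|L-U\|\leq\delta/8 .
\end{equation}
Another contour shift gives $L(z)=\int\varphi(t-z)U(t)\,dt$ for every complex $z$. Since $|\sin(\Omega z)/z|\leq\Omega e^{\Omega|\mathrm{Im}\,z|}$, we have
\begin{equation}\label{eq:kernel}
|\varphi(t-z)|\leq A\,e^{-(t-\mathrm{Re}\,z)^2}\quad\text{for }|\mathrm{Im}\,z|\leq\tfrac34,\qquad\text{where } A=Ce^{\Omega}.
\end{equation}

\medskip\noindent\emph{Step 3: a Lindbladian that fixes $\bar\rho$.}
Define
\[
L_1=L,\qquad L_2=\bar\rho^{1/2}L\bar\rho^{-1/2}=L(i/2),\qquad Q=L_1^\dagger L_1+L_2^\dagger L_2,\qquad G=-\int\frac{Q(t+i/4)}{\cosh2\pi t}\,dt ,
\]
and
\[
\cL(\sigma)=L_1\sigma L_1^\dagger+L_2\sigma L_2^\dagger+G\sigma+\sigma G^\dagger .
\]
Work in an eigenbasis of $\bar H$, and let $p_j$ be the eigenvalues of $\bar\rho$. The identity $\int e^{i\nu t}\,dt/\cosh2\pi t=1/(2\cosh(\nu/4))$ gives
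\[
G_{jk}=-\frac{\sqrt{p_j}}{\sqrt{p_j}+\sqrt{p_k}}\;Q_{jk}.
\]
It follows that
\[
G+G^\dagger=-Q,\qquad G\bar\rho+\bar\rho\,G^\dagger=-\bar\rho^{1/2}Q\bar\rho^{1/2}.
\]
The first identity says that $\cL$ is the Lindbladian with jumps $L_1,L_2$ and Hamiltonian $\frac i2(G-G^\dagger)$. The definition of $L_2$ gives $\sum_jL_j\bar\rho L_j^\dagger=\bar\rho^{1/2}Q\bar\rho^{1/2}$, so the second identity says that $\cL(\bar\rho)=0$.

We have $Q(z)=L(z)^2+L(z-i/2)L(z+i/2)$. Hence Eqn.~(\ref{eq:kernel}) yields representations
\begin{equation}\label{eq:rep}
L_j=\int\varphi_j(t)\,U(t)\,dt\quad(j=1,2),\qquad G=\iint\varphi_3(t,t')\,U(t)U(t')\,dt\,dt',
\end{equation}
with explicit scalar kernels satisfying $|\varphi_j(t)|\leq Ae^{-t^2}$ and $|\varphi_3(t,t')|\leq CA^2e^{-|t|-|t'|}$. For the last bound we used $e^{-(t-x)^2}\leq e^{1/4}e^{|x|-|t|}$ and $\int e^{2|x|}\,dx/\cosh2\pi x<\infty$. In particular $\|\cL\|_\diamond\leq\lambda:=CA^2$, and we take $\lambda\geq1$.

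\medskip\noindent\emph{Step 4: the time average recovers the box.}
Let $\tau=\delta^2/(256\lambda^2)$, and let $M$ be the least power of two with $M\geq512/(\tau\delta^2)$. Define channels on $\Lambda$ by
\[
\cE(\sigma)=\tr_{X'}\big[e^{\tau\cL}(\sigma\otimes\rho^X)\big],\qquad\cA=\frac1M\sum_{j=0}^{M-1}\cE^j .
\]
Each application of $\cE$ uses a new ancilla. Both channels fix $\rho$. The ideal recovery map is $\cM_0(\sigma_{X^c})=\cA(\rho^X\otimes\sigma_{X^c})$, where now $\rho^X$ is placed on $X$.

Let $g$ be Hermitian with $\|g\|\leq1$, and put $f=\cA^\dagger(g)$. Then $f$ is Hermitian and $\|f\|\leq1$. The sum defining $\cA$ telescopes, so $\|\cE^\dagger(f)-f\|\leq2/M$. Regard $f$ also as the operator $f\otimes1$ on $\Lambda\cup X'$, and set
\[
\dot f=\tr_{X'}\big[(1\otimes\rho^X)\,\cL^\dagger(f)\big].
\]
Since $\tau\lambda\leq1$, we have $\|\cE^\dagger(f)-f-\tau\dot f\|\leq\tau^2\lambda^2$. Therefore
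\[
\|\dot f\|\leq\frac2{M\tau}+\tau\lambda^2\leq\frac{\delta^2}{128}.
\]
Expanding with $G+G^\dagger=-Q$ gives Lindblad's dissipation identity \cite{Lindblad},
\[
\cL^\dagger(f^2)-f\cL^\dagger(f)-\cL^\dagger(f)f=\sum_{j=1,2}[L_j,f]^\dagger[L_j,f].
\]
Take the expectation in $\bar\rho$. The first term vanishes because $\cL(\bar\rho)=0$. The next two involve only $\dot f$, because $f$ acts trivially on $X'$. Thus
\begin{equation}\label{eq:comm}
\big\|[L,f]\,\bar\rho^{1/2}\big\|_2^2\leq-\tr\big(\rho\{f,\dot f\}\big)\leq2\|\dot f\|\leq\delta^2/64 .
\end{equation}
Finally, $\tr_{X'}(U\bar\rho U)=\rho^X\otimes\rho_{X^c}$ and $\cA(\rho)=\rho$. The Cauchy--Schwarz inequality and Eqns.~(\ref{eq:LU}) and (\ref{eq:comm}) give
\begin{align*}
\big|\tr\big[g\,(\cM_0(\rho_{X^c})-\rho)\big]\big|
&=\big|\tr\big[\bar\rho\,(UfU-f)\big]\big|=\big|\tr\big(\bar\rho\,U[f,U]\big)\big|\\
&\leq\big\|[f,U]\,\bar\rho^{1/2}\big\|_2\leq\big\|[f,L]\,\bar\rho^{1/2}\big\|_2+2\|U-L\|\leq3\delta/8 .
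\end{align*}
As $g$ was arbitrary, $\|\cM_0(\rho_{X^c})-\rho\|_1\leq3\delta/8$.

\medskip\noindent\emph{Step 5: locality and gate count.}
Let $\gamma=c\delta/(MA)$ with $c$ small. All of $A$, $M$ and $1/\gamma$ are at most $e^{O(n^{D-1})}\poly(1/\delta)$. We modify the integrals in Eqn.~(\ref{eq:rep}) in four ways:
\begin{enumerate}
\item[(a)] restrict the times to $[-T,T]$, with $T=O(\log(A/\gamma))$;
\item[(b)] replace $H$ by $H^{X^{+R}}$ in $U(t)$, using Eqn.~(\ref{eq:LR}) with $R=O(\log(A|X|/\gamma))$;
\item[(c)] round the argument of $U(t)$, now Lipschitz with constant $O(|X^{+R}|)$, to a grid of $\poly(n,A,1/\gamma)$ points;
\item[(d)] replace the evolutions at these grid points by the circuits of (S2).
\end{enumerate}
By the bounds on the kernels, the resulting operators $L_1',L_2',G'$ can be made $\gamma$-close to $L_1,L_2,G$ in operator norm. They are linear combinations of $\poly(n,A,1/\gamma)$ circuits on $X^{+R}\cup X'$, with coefficients of total absolute value $O(A^2)$.

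Let $\cL'$ be the Lindbladian with jumps $L_1',L_2'$ and Hamiltonian $\frac i2(G'-G'^\dagger)$. Then $\|\cL'-\cL\|_\diamond\leq CA\gamma$. We implement $e^{\tau\cL'}$ by (S3) and prepare $\rho^X$ by Lemma~\ref{lem:box}, both with error $\gamma$. This realizes $\cE$ with error $CA\gamma$.

The circuit $\cM$ prepares $\rho^X$ on $X$, draws $j<M$ uniformly, and applies the circuit for $\cE$ a total of $j$ times. It differs from $\cM_0$ by at most $CMA\gamma\leq\delta/2$. Its size and the value of $R$ are as claimed.
\end{proof}

The volume of $X$ enters this proof only through polynomial factors. The exponential cost comes from Eqn.~(\ref{eq:strip}) and from Lemma~\ref{lem:box}, and both are governed by the number of terms crossing a surface.

\subsection{The main theorem}

We now use the recovery map to move along a path of Gibbs states.

\begin{thm}\label{thm:main}
Let $H_0,\dots,H_m$ be a path of admissible Hamiltonians, let $\ell\geq r$ be an integer, and let $0<\eps<1/2$. There is a circuit $\bF$ of size $e^{O(\ell^{D-1})}\poly(mN/\eps)$ such that
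\begin{equation}\label{eq:main}
\big\|\bF(\rho[H_0])-\rho[H_m]\big\|_1\leq\Xi(\ell)+\eps .
\end{equation}
The circuit treats the segments in order. For each segment it applies a sequence of channels, each acting on $\{x_Z\}^{+R}$ for some $Z$ with $v_Z\neq0$ on that segment, where $R=O(\ell^{D-1}+\log(mN/\eps))$.

In particular, if $D=2$ and the path is $(K,\xi)$-clustering, then error $2\eps$ is reached with size
\begin{equation}\label{eq:poly}
(K/\eps)^{O(\xi)}\,\poly(mN/\eps).
\end{equation}
\end{thm}

\begin{proof}
Let $\delta<1/2$ and $\tau\leq1/(4J)$ be parameters, with $1/\tau$ an integer. Fix $s\in\{0,\tau,\dots,m-\tau\}$. We construct a channel that takes $\rho=\rho_s$ close to $\rho_{s+\tau}$. Throughout, $\cU_t$ is generated by $H(s)$, and $\langle O\rangle=\tr(O\rho)$.

Consider one set $Z$ with $v_Z\neq0$. Write $X=X_Z$, $\chi_Z=\chi_Z(s,\ell)$ and $u=v_Z+2J$, so that $0\leq u\leq4J$. Let $\cM$ be the recovery map of Theorem~\ref{thm:recovery} for $H(s)$ and $X$, with accuracy $\delta$. Define
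\[
\cI_Z(\sigma)=W_0\sigma W_0+\cM\big(\tr_X[W_1\sigma W_1]\big),\qquad W_0=(1-\tau u)^{1/2},\quad W_1=(\tau u)^{1/2}.
\]
This channel measures $u$ weakly, and on outcome $1$ it erases and restores $X$. Since $W_1$ acts inside $X$, we have $\tr_X[W_1\rho W_1]=\tau\tr_X(u\rho)$. By Eqn.~(\ref{eq:dual}), which is unchanged when a constant is added to $v_Z$, this is within $\tau\chi_Z$ of $\tau\langle u\rangle\rho_{X^c}$. Hence
\[
\big\|\cM\big(\tr_X[W_1\rho W_1]\big)-\tau\langle u\rangle\rho\big\|_1\leq\tau\chi_Z+4J\tau\delta .
\]
Also $W_0\rho W_0=\rho-\frac\tau2\{u,\rho\}+O(\tau^2)$. The shift by $2J$ cancels between the two outcomes, and we get
\begin{equation}\label{eq:I}
\Big\|\cI_Z(\rho)-\rho-\tau\Big(-\frac12\{v_Z,\rho\}+\langle v_Z\rangle\rho\Big)\Big\|_1\leq\tau\chi_Z+C(\tau\delta+\tau^2).
\end{equation}

Now apply $\cI_Z$ at a random time, that is, let $\cS_Z=\int w(t)\,\cU_t\circ\cI_Z\circ\cU_{-t}\,dt$. Since $\cU_t$ fixes $\rho$ and preserves the trace norm, we may average Eqn.~(\ref{eq:I}) and sum over $Z$. Comparing with Eqn.~(\ref{eq:bpn}) for $V=\sum_Zv_Z$ gives
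\begin{equation}\label{eq:tangent}
\Big\|\sum_Z(\cS_Z-\id)(\rho)-\tau\,\partial_s\rho_s\Big\|_1\leq\tau\sum_Z\chi_Z+CN(\tau\delta+\tau^2).
\end{equation}

Enumerate these channels as $\cS_1,\dots,\cS_k$, with $k=O(N)$, and let $\bF_s=\cS_k\cdots\cS_1$. We have $\|W_0-1\|\leq4J\tau$ and $\|W_1\|^2\leq4J\tau$, so $\|\cS_j-\id\|_\diamond\leq C\tau$. Consequently
\[
\bF_s(\rho)-\rho=\sum_j\cS_k\cdots\cS_{j+1}(\cS_j-\id)(\rho)=\sum_j(\cS_j-\id)(\rho)+O(N^2\tau^2).
\]
By Eqn.~(\ref{eq:deriv}), $\rho_{s+\tau}=\rho_s+\tau\,\partial_s\rho_s+O(N^2\tau^2)$. Together with Eqn.~(\ref{eq:tangent}), this shows
\begin{equation}\label{eq:slice}
\|\bF_s(\rho_s)-\rho_{s+\tau}\|_1\leq\tau\sum_Z\chi_Z(s,\ell)+C(N\tau\delta+N^2\tau^2).
\end{equation}

Compose the $m/\tau$ channels $\bF_s$. Their errors add. By Eqns.~(\ref{eq:dual}) and (\ref{eq:deriv}), each $\chi_Z$ is Lipschitz in $s$ on every segment, with constant $O(N)$. The Riemann sum arising from Eqn.~(\ref{eq:slice}) is therefore at most $\Xi(\ell)+CmN^2\tau$, and the total error is at most
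\[
\Xi(\ell)+Cm(N\delta+N^2\tau).
\]
We choose $\delta$ of order $\eps/(mN)$ and $\tau$ of order $\eps/(mN^2)$, so that the second term is at most $\eps/2$.

There are $O(mN/\tau)$ channels $\cS_Z$ in all. By Theorem~\ref{thm:recovery} and (S1), each $\cI_Z$ has size $e^{O(\ell^{D-1})}\poly(mN/\eps)$ and acts within distance $O(\ell^{D-1}+\log(mN/\eps))$ of $x_Z$. By Lemma~\ref{lem:avg}, bounds of the same form hold for an implementation of $\cS_Z$ with error $c\eps\tau/(mN)$. These errors sum to at most $\eps/2$, which proves Eqn.~(\ref{eq:main}). For Eqn.~(\ref{eq:poly}), take $\ell=r+\lceil\xi\log(K/\eps)\rceil$.
\end{proof}

\subsection{Implications of Theorem \ref{thm:main}}

\paragraph{Uniform clustering:}
Under the assumption of Ref.~\cite{BK} we can switch on the interactions one site at a time. A suitable order of the sites makes the circuit shallow as well as small.

\begin{thm}\label{thm:uniform}
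Let $H$ be admissible and uniformly $(K,\xi)$-clustering, let $0<\eps<1/2$, and put $\ell_0=\xi\log(KN/\eps)$. There is a channel $\bF=\bF^{(D)}\cdots\bF^{(0)}$ such that
\[
\|\bF(\sigma)-\rho[H]\|_1\leq\eps\qquad\text{for every input state }\sigma .
\]
Each of the $D+1$ layers is a tensor product of circuits acting on disjoint boxes of side $O(\ell_0^{D-1})$, and the total size is $\exp(O(\ell_0^{D-1}))$. For $D=2$ there are three layers, the range is $O(\xi\log(KN/\eps))$, and the size is $(KN/\eps)^{O(\xi)}$.
\end{thm}

\begin{proof}
Order the sites as $y_1,\dots,y_N$, for now arbitrarily. Let $Y_j=\{y_1,\dots,y_j\}$, and consider the path $H_j=H^{Y_j}$ of Hamiltonians on $\Lambda$. It runs from $H_0=0$ to $H_N=H$. On the $j$th segment only the $O(1)$ terms with $y_j\in Z\subset Y_j$ change.

We first bound $\Xi$. Fix $s$ in the $j$th segment, one of the changing terms $v_Z$, and $\ell\geq8r$. The state $\omega=\rho[H_{j-1}]$ is $\rho^{Y_{j-1}}$ tensored with a maximally mixed state. It satisfies Eqn.~(\ref{eq:uniform}) for observables anywhere in $\Lambda$, since these may be replaced by their normalized partial traces over $Y_{j-1}^c$. By Theorem~\ref{thm:bp},
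\[
\rho_s=\eta\,\omega\,\eta^\dagger/z,\qquad z=\tr e^{-H(s)}/\tr e^{-H_{j-1}}\geq e^{-\|H(s)-H_{j-1}\|}\geq c .
\]
The truncation $\eta'=\eta_{\ell/4}$ is supported within distance $\ell/4+2r\leq\ell/2$ of $x_Z$. Let $g$ be supported outside $X_Z$, with $\|g\|\leq1$, so that $g$ commutes with $\eta'$. For $f=v_Z$ and for $f=1$,
\[
\tr(\rho_sfg)\approx z^{-1}\tr(\omega\,\eta'^\dagger f\eta'\,g)\approx z^{-1}\tr(\omega\,\eta'^\dagger f\eta')\tr(\omega g)\approx\tr(\rho_sf)\tr(\omega g).
\]
The first and last steps have error $O(e^{-c\ell})$. The middle step has error $O(Ke^{-\ell/(2\xi)})$, by Eqn.~(\ref{eq:uniform}). The case $f=1$ allows us to replace $\tr(\omega g)$ by $\tr(\rho_sg)$ in the case $f=v_Z$. Summing over the changing terms and the segments,
\[
\Xi(\ell)\leq CN\big(e^{-c\ell}+Ke^{-\ell/(2\xi)}\big).
\]
This is at most $\eps/2$ for some $\ell=O(\ell_0)$. Theorem~\ref{thm:main}, with accuracy $\eps/2$, gives a circuit of size $\exp(O(\ell_0^{D-1}))$ that maps the maximally mixed state to within $\eps$ of $\rho[H]$. The channels of the $j$th segment act within an integer distance $R'=O(\ell_0^{D-1})$ of $y_j$, and $R'$ does not depend on the order of the sites.

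It remains to choose the order. Put $d=2R'$. Call a colour $i\in\{0,\dots,D\}$ \emph{available} at $y$ if no coordinate of $y$ lies in $[id,(i+1)d)$ modulo $(D+1)d$. Each of the $D$ coordinates excludes one colour, so some colour is available at every site. Give each site its smallest available colour, and order the sites by colour.

The points at which colour $i$ is available form cubes of side $Dd$, at mutual distance greater than $d$. Channels belonging to different cubes therefore act on disjoint boxes of side $(D+1)d$. The part $\bF^{(i)}$ of the circuit that treats colour $i$ is a tensor product over these boxes. We absorb into $\bF^{(0)}$ an initial reset of every site to the maximally mixed state, which removes the dependence on $\sigma$.
\end{proof}

\paragraph{The high-temperature phase:}
Restore the inverse temperature $\beta$, and take the single segment from $0$ to $\beta H$. Suppose that the Gibbs states of the whole lattice satisfy
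\begin{equation}\label{eq:cool}
\Cov_{\rho[\beta'H]}(h_Z,g)\leq K\,\|g\|\,e^{-\dist(Z,\,\mathrm{supp}\,g)/\xi}\qquad\text{for all }0\leq\beta'\leq\beta ,
\end{equation}
for every term $h_Z$ and every $g$ supported outside $Z$, with $K=\poly(N)$ and $\xi$ constant. Then $\Xi(\ell)\leq CNKe^{-\ell/\xi}$. By Theorem~\ref{thm:main}, in two dimensions $\rho[\beta H]$ can be prepared in time $\poly(N/\eps)$. No threshold on $\beta$ is imposed, and nothing is assumed about subregions. One may also go around a phase transition by varying fields or couplings. Reversing a path leaves $\Xi$ unchanged. So any two Gibbs states in the plane that are joined by a clustering path, with $m,K=\poly(N)$ and constant $\xi$, can be converted into each other by circuits of polynomial size.

\paragraph{Disordered systems:}
The bound (\ref{eq:main}) depends only on the sum $\Xi(\ell)$, and the circuit does not need to know where correlations are large. Suppose that the couplings are random and bounded, and that $\mathbb{E}\,\Xi(\ell)\leq Ke^{-\ell/\xi}$. Take $\ell=r+\lceil\xi\log(K/(p\eps))\rceil$. By Markov's inequality, the error is at most $2\eps$ with probability at least $1-p$ over the disorder. In two dimensions the running time is still polynomial, now also in $1/p$. Clustering on average therefore suffices, even in the presence of rare strongly correlated regions.

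\paragraph{Free energy:}
Along any path, $\log\tr e^{-H_m}-\log\tr e^{-H_0}=-\int_0^m\sum_Z\tr(\rho_sv_Z)\,ds$. Stopping a path early does not increase $\Xi$, so each $\rho_s$ can be prepared as in Theorem~\ref{thm:main}. The integrand is $O(N)$ in absolute value, and the integral can be estimated by sampling $s$ and $Z$ and measuring $v_Z$. In two dimensions, under either Eqn.~(\ref{eq:uniform}) or Eqn.~(\ref{eq:cool}) with $K=\poly(N)$ and constant $\xi$, this estimates the partition function to relative error $\eps$, with high probability, in quantum time $\poly(N/\eps)$.

\section{Outlook}

We have shown that the gate cost of recovering a region of a thermal state is at most exponential in its boundary. In two dimensions this turns decay of correlations, either uniform or along a path, into a polynomial-time preparation algorithm. We made no attempt to optimize the polynomial. Its degree grows with the inverse temperature and the correlation length, and the algorithms of Refs.~\cite{RFA,RF,HIY} are much faster where their assumptions hold.

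Three questions remain. First, we have not determined whether the exponent $D-1$ is optimal under our assumptions. Second, for $D\geq3$ our recovery map has range $n^{D-1}$, because its long running time amplifies the Lieb--Robinson tails. Recovery maps of much shorter range exist \cite{NK}, and one would like to achieve both the short range and the boundary-law gate count. Third, our assumptions involve a family of Gibbs states. In two dimensions it is conceivable that clustering of the target state alone implies the existence of a polynomial-size preparation circuit. A natural step would be to extend Theorem~\ref{thm:recovery} to long thin strips, with a cost exponential only in their width.

\end{document}
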